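\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\G{{\Gamma}}
\newcommand\g{{\gamma}}
\newcommand\glnr{{GL_n(\R)}}
\newcommand\glnz{{GL_n(\Z)}}
\newcommand\slnr{{SL_n(\R)}}
\newcommand\St{{\mathcal S}}
\newcommand\mf{\mathfrak}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tr{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{whyte}{Whyte's Theorem}

\begin{document}
\title{Envelopes of Linear Groups and Graphs of $\Z^n$s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the subgroups of $\glnr$ up to conjugacy and finite Hausdorff distance. Two subgroups are equivalent exactly when, after conjugating and passing to finite index, they are cobounded in a common closed subgroup. This makes Whyte's quasi-isometry classification of graphs of $\Z^n$s algebraic for every $n$. We also prove his conjecture on discrete Zariski dense subgroups, and show that a group quasi-isometric to $\Z^n\rtimes F$, with $F$ a finitely generated Zariski dense free subgroup of $SL_n(\Z)$, is commensurable with it.
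\end{abstract}

\maketitle

\section*{Introduction}

By a {\bf graph of $\Z^n$s} we mean the fundamental group of a finite graph of groups whose vertex and edge groups are virtually $\Z^n$ and whose Bass--Serre tree has infinitely many ends. Such a group commensurates its vertex groups, so it has a homomorphism to $GL_n(\Q)$. The image is its {\bf holonomy}. We say that the group has
\begin{itemize}
\item {\bf type I} if it is virtually $\Z^n\rtimes F$ for a free subgroup $F$ of $\glnz$;
\item {\bf type II} if it is virtually the ascending HNN extension of $\Z^n$ defined by an integer matrix $M$ with $|\det M|>1$;
\item {\bf type III} otherwise.
\end{itemize}
Two subgroups of a Lie group are {\bf Hausdorff equivalent} if one is at finite Hausdorff distance from a conjugate of the other. Our starting point is the main result of \cite{Whyte}; see also the appendix by Whyte to \cite{Carette}.

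\begin{whyte}[{\cite[Theorem 0.1]{Whyte}}]
Quasi-isometric graphs of $\Z^n$s have the same type, and their holonomies are Hausdorff equivalent in $\glnr$. Two groups of type III with Hausdorff equivalent holonomies are quasi-isometric.
\end{whyte}

This reduces the classification to a second problem in coarse geometry, that of deciding when two linear groups are Hausdorff equivalent. Every finitely generated subgroup of $GL_n(\Q)$ is a holonomy, so nothing can be assumed about discreteness or about the Zariski closure. The second problem is solved in \cite{Whyte} for $n\le2$, and is left open for larger $n$, even for Zariski dense free subgroups of $SL_n(\Z)$.

We solve it for all $n$ and all subgroups. There is an obvious way to change a group without leaving its Hausdorff class: pass to a subgroup of finite index, and then to a closed group in which that subgroup is cobounded. We do this for as long as the dimension can be raised.

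\begin{defn}
A closed subgroup of a Lie group $G$ is {\bf saturated} if none of its finite index subgroups is cocompact in a closed subgroup of $G$ of larger dimension. An {\bf envelope} of a subgroup $H$ is a saturated subgroup which contains a finite index subgroup of $H$ as a cobounded subgroup.
\end{defn}

Envelopes exist for dimension reasons. In $\glnr$, for instance, $O(n)$ is an envelope of the trivial group, and $\slnr$ is an envelope of its cocompact lattices and of its upper triangular subgroup. We will show that the choices made along the way do not matter, and that the outcome is a complete invariant.

For a real algebraic group $D$, let $D^+$ be the subgroup generated by the one parameter subgroups with real eigenvalues. It is closed, normal and cocompact. The main results are as follows.

\begin{theorem}\label{thm:main}
Two graphs of $\Z^n$s, $G_1$ and $G_2$, are quasi-isometric if and only if they have the same type and the corresponding condition holds.
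\begin{itemize}
\item[(I)] There are a free group $F$ and faithful representations $\rho_1,\rho_2:F\to\glnz$, with $\Z^n\rtimes_{\rho_i}F$ of finite index in $G_i$, such that the two projections $D^+\to\glnr$ are isomorphic representations. Here $D\subset\glnr\times\glnr$ is the Zariski closure of $(\rho_1,\rho_2)(F)$.
\item[(II)] The two defining matrices have positive powers with the same absolute Jordan form.
\item[(III)] The envelopes in $\glnr$ of the two holonomies have conjugate subgroups of finite index.
\end{itemize}
\end{theorem}

Case II is the theorem of Farb and Mosher \cite{FM}, included for completeness. Cases I and III come from Whyte's Theorem and the following result, whose proof is independent of \cite{Whyte}.

\begin{theorem}\label{thm:hausdorff}
Let $H_1$ and $H_2$ be arbitrary subgroups of a real linear algebraic group $G$. The following are equivalent.
\begin{enumerate}
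\item $H_1$ and $H_2$ are Hausdorff equivalent in $G$.
\item Some closed subgroup of $G$ contains, as cobounded subgroups, conjugates of finite index subgroups of $H_1$ and of $H_2$.
\item Any envelope of $H_1$ and any envelope of $H_2$ have conjugate subgroups of finite index.
\end{enumerate}
\end{theorem}

A more precise form, Theorem \ref{thm:precise}, also restricts the conjugating element. It gives the next statement, which for $G=\slnr$ is Conjecture 4.5 of \cite{Whyte}.

\begin{corollary}\label{cor:conjecture}
Let $G$ be a connected semisimple linear Lie group without compact factors. Let $\G$ be a discrete Zariski dense subgroup which meets no nontrivial connected normal subgroup of $G$ cocompactly. Then every subgroup of $G$ at finite Hausdorff distance from $\G$ is commensurable with $\G$.
\end{corollary}

For simple $G$ the condition on normal subgroups just says that $\G$ is not cocompact. We do not assume that $\G$ is finitely generated.

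For groups of type I the classification often amounts to rigidity.

\begin{theorem}\label{thm:rigid}
Let $F$ be a finitely generated non-Abelian free subgroup of $\glnz$, with Zariski closure $Z$. Suppose that $Z^+$ has finite index in $Z$, as happens when $Z$ is semisimple without compact factors. Then every finitely generated group quasi-isometric to $\Z^n\rtimes F$ is abstractly commensurable with it.
\end{theorem}

In section \ref{sec:applications} we show that the hypothesis on $Z$ cannot be dropped. We also show that no algorithm decides whether two graphs of $\Z^4$s are quasi-isometric, so no form of the classification can be effective. As in \cite{Whyte}, we do not treat Bass--Serre trees with two ends.

Theorem \ref{thm:hausdorff} has several predecessors besides the case of $GL_2(\R)$. Hausdorff distance was studied for one parameter subgroups by Benardete \cite{Benardete} and for connected unimodular subgroups by Witte \cite{Witte}. For non-uniform lattices, Corollary \ref{cor:conjecture} follows from the theorems of Ratner and Shah \cite[Lemma 4.3]{Whyte}; see \cite{Grayevsky} for the related work of Schwartz and Eskin and for a sublinear version. Orbits of Zariski dense groups on $G/\G$ can also be approached through stationary measures \cite{BQ,EL}.

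Our proof uses no measure classification. It studies the group $\St$ of all $g$ for which $gH$ is at finite distance from $H$. If $\St$ contains a suitable one parameter subgroup, then we can divide by a normal subgroup and use induction (section \ref{sec:controlled}). If not, we prove a discreteness statement (section \ref{sec:reduced}). The mechanism there goes back to Furstenberg's lemma on non-lacunary semigroups \cite{Furstenberg} and its matrix versions \cite{GS,Muchnik}: a closed invariant set which accumulates at the origin must contain an arc. The non-lacunarity comes from the $p$-adic method of Prasad and Rapinchuk \cite{PrR}.

\subsection{Notation}

An {\bf algebraic group} is a subgroup of some $\glnr$ which has finite index in its Zariski closure. It is a Lie group with finitely many components. Topological words refer to the usual topology unless we say otherwise, and $L^0$ is the identity component of $L$. A matrix $X$, or the group $\exp(\R X)$, is {\bf split} if $X$ has only real eigenvalues. We use standard structure theory freely. In particular, compact linear groups are Zariski closed, and an algebraic group is amenable if and only if it is compact modulo its solvable radical.

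For subsets of a Lie group, $A\prec B$ means that $A\subset BC$ for some compact set $C$. We write $A\sim B$ if $A\prec B$ and $B\prec A$. This says that $A$ and $B$ are at finite Hausdorff distance in a proper left invariant metric. The relation is unchanged on passing to a closed subgroup containing both sets. Note that $A\prec B$ implies $A'A\prec A'B$ for every set $A'$, and that $gAg^{-1}\sim gA$. A subgroup $H$ of $E$ is {\bf cobounded} in $E$ if $E\prec H$. Two subgroups are {\bf commensurable} if their intersection has finite index in each.

\section{Controlled Sets}\label{sec:controlled}

Fix an algebraic group $G$, with Lie algebra $\mf g$, and a closed subgroup $H$.

\begin{defn}
A set $A\subset G$ is {\bf controlled} if $AH\prec H$ and $A^{-1}H\prec H$. The union of the controlled sets is the {\bf coarse stabilizer} $\St=\{g\in G: gH\sim H\}$. We call $H$ {\bf reduced} if no nontrivial split one parameter subgroup of $G$ is controlled.
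\end{defn}

\begin{lemma}\label{lem:basic}
Subsets, inverses, closures, finite unions and finite products of controlled sets are controlled. Every subgroup $H'\sim H$ is controlled. So is every subgroup $M\prec H$ which is normalized by $H$.
\end{lemma}

\begin{proof}
Suppose that $AH\subset HC$ and $BH\subset HC'$ with $C,C'$ compact. Then $ABH\subset HCC'$, and $\bar AH\subset HC$ because $HC$ is closed. The first assertion follows. For the others, $H'H\prec H'H'=H'\prec H$ and $MH=HM\prec HH=H$.
\end{proof}

We use this lemma constantly and without comment. It shows that $\St$ is a group, though in general not a closed one. By Yamabe's theorem \cite{Yamabe}, a path connected subgroup of a Lie group is a connected Lie subgroup. So the path component $P$ of the identity in $\St$ is a connected Lie subgroup of $G$. Its Lie algebra $\mf p$ is invariant under $\Ad(\St)$.

\begin{lemma}\label{lem:limit}
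Subsets of $P$ which are compact in its Lie topology are controlled. If $A$ is controlled, and $\Ad(A)$ preserves a subspace $\mf m\subset\mf p$ and is unbounded on it, then $\mf m$ contains a nonzero nilpotent matrix $X$ with $\exp(\R X)$ controlled.
\end{lemma}

\begin{proof}
Let $C_m$ be the closed ball of radius $m$ in $G$. The sets $\{g:g^{\pm1}H\subset HC_m\}$ are closed and controlled, and they cover $P$. By Baire's theorem, one of them contains a nonempty open subset of $P$. Any compact subset of $P$ is covered by finitely many $P$-translates of this open set, so it is controlled.

Now choose $X_0\in\mf m$ and $a_l\in A$ with $r_l=\|\Ad(a_l)X_0\|\to\infty$. We may assume that $\Ad(a_l)X_0/r_l$ converges to some $X\neq0$. The eigenvalues of these matrices tend to zero, so $X$ is nilpotent. For every $t$,
$$\exp(tX)=\lim_{l} a_l\exp(tX_0/r_l)a_l^{-1}$$
lies in the closure of the controlled set $A\exp([-1,1]X_0)A^{-1}$.
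\end{proof}

When $H$ is not reduced, the next proposition lets us lower the dimension of $G$.

\begin{proposition}\label{prop:normal}
Suppose that $G$ is connected, that $\St$ is Zariski dense in $G$, and that $H$ is not reduced. Then $G$ has a controlled closed normal subgroup $N$, of positive dimension and with finitely many components, such that $G/N$ is isomorphic as a Lie group to an algebraic group.
\end{proposition}

\begin{proof}
Let $\mf c$ be the set of split $X\in\mf g$ with $\exp(\R X)$ controlled. It is invariant under $\Ad(\St)$, so its span $\mf q\subset\mf p$ is a nonzero ideal of $\mf g$. Let $\mf r$ be the solvable radical of $\mf g$, and let $\mf u$ be the Lie algebra of the unipotent radical. Thus $\mf u$ is the set of nilpotent matrices in $\mf r$, and $[\mf g,\mf r]\subset\mf u$.

In the first two cases below we find a nontrivial controlled connected normal algebraic subgroup $M$. We then take $N$ to be the intersection of $G$ with the Zariski closure of $M$. This group is normal and contains $M$ with finite index, so it is controlled, and $G/N$ is algebraic.

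{\bf Case 1: $\mf c\cap\mf u\neq0$.} The span of $\mf c\cap\mf u$ is a nilpotent ideal of $\mf g$, say of class $s$. The last nonzero term $\mf m$ of its lower central series is an Abelian ideal of $\mf g$. It is spanned by brackets $X=[\dots[X_1,X_2],\dots,X_s]$ with $X_j\in\mf c\cap\mf u$. For such a bracket, $\exp(tX)$ is the iterated group commutator of $\exp(tX_1),\exp X_2,\dots,\exp X_s$. So $\exp(\R X)$ is controlled. The group $M=\exp\mf m$ is a product of finitely many of these one parameter groups, so it is controlled too.

Assume from now on that $\mf c\cap\mf u=0$. For $X\in\mf c$ the operator $\ad X$ has real eigenvalues, so $\exp(\R\ad X)$ is unbounded on any invariant subspace on which $\ad X\ne0$. By Lemma \ref{lem:limit}, every ideal $\mf m\subset\mf q$ of $\mf g$ with $[\mf q,\mf m]\neq0$ contains a nonzero nilpotent element of $\mf c$. The radical of $\mf q$ lies in $\mf r$ and so contains no such element. It is therefore central in $\mf q$, and $\mf q$ is reductive.

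{\bf Case 2: $\mf q$ is not Abelian.} Let $\mf m$ be a simple ideal of $\mf q$. Being perfect, it is an ideal of $\mf g$. The corresponding connected subgroup $M\subset P$ is algebraic and has finite center. As we just saw, $\mf m$ contains a nonzero nilpotent element of $\mf c$. The Jacobson--Morozov theorem gives a nontrivial homomorphism $SL_2(\R)\to M$ under which the upper unipotent group $U$ has controlled image. Since $SL_2(\R)=SO(2)\,U\,SO(2)$, the whole image is controlled.

Hence, for some Cartan decomposition $M=K\exp(\mf a)K$, the subspace $\mf a$ contains a nonzero element of $\mf c$. The Weyl group acts irreducibly on $\mf a$, and it preserves $\mf c\cap\mf a$ because $K\subset\St$. So $\mf c\cap\mf a$ spans $\mf a$, and $\exp\mf a$ is controlled. The compact group $K$ is controlled by Lemma \ref{lem:limit}. Therefore $M$ is controlled.

{\bf Case 3: $\mf q$ is Abelian.} A sum of commuting elements of $\mf c$ lies in $\mf c$, so $\mf q=\mf c$. Then $[\mf g,\mf q]\subset\mf c\cap\mf u=0$. Take $0\ne X\in\mf q$. It is central and not nilpotent, so it has a nonzero real eigenvalue. The corresponding generalized eigenspace is $G$-invariant. The determinant on this space is a homomorphism $\chi:G\to\R_{>0}$ which maps $N=\exp(\R X)$ isomorphically onto $\R_{>0}$. Thus $G=N\times\ker\chi$, and $\ker\chi$ is algebraic.
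\end{proof}

\section{Reduced Subgroups}\label{sec:reduced}

Throughout this section $G$ is connected, $\St$ is Zariski dense in $G$, and $H$ is reduced. We also assume that $H$ is a Zariski dense subgroup of a connected algebraic group $Z\subset G$. We will construct a semisimple quotient of $G$ to which closed controlled sets map properly and with discrete image.

\subsection{Properness}

\begin{lemma}\label{lem:abelian}
If $A$ is a closed normal subgroup of $H$ and $[A,A]$ is relatively compact, then $A$ is compact.
\end{lemma}

\begin{proof}
Let $A_1$ be the identity component of the Zariski closure of $A$. Its commutators lie in a compact group. So its unipotent radical is central, and its Levi factor has compact derived group. Hence $A_1=K_1\times W$, where $K_1$ is the unique maximal compact subgroup and $W=A_1^+$ is a vector group all of whose one parameter subgroups are split. Both factors are normalized by $H$.

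Let $W_1$ be the linear span of the projection of $A\cap A_1$ to $W$. A subgroup of a vector space is cobounded in its span, so $W_1\prec A\subset H$. Since $H$ normalizes $W_1$, it is controlled. As $H$ is reduced, $W_1$ is trivial. So the finite index subgroup $A\cap A_1$ of $A$ lies in $K_1$.
\end{proof}

\begin{lemma}\label{lem:proper}
If $N$ is a closed amenable normal subgroup of $Z$, then $H\to Z/N$ is proper.
\end{lemma}

\begin{proof}
The Lie algebra of $H^0$ lies in $\mf p$, so $\Ad(H)$ is bounded on it by Lemma \ref{lem:limit}. It is therefore a compact Lie algebra, and $[H^0,H^0]$ is compact. By Lemma \ref{lem:abelian}, $H^0$ is compact. It is normal in $Z$ by Zariski density. So $H_1=H/H^0$ is a discrete Zariski dense subgroup of the algebraic group $Z_1=Z/H^0$. Let $R$ be the connected solvable radical of $Z_1$.

We claim that $H_1\cap R$ is finite. Otherwise, let $\Delta$ be its intersection with the Zariski identity component of its Zariski closure. All terms of the derived series of $\Delta$ have Zariski connected closure. So the last nontrivial term is an infinite Abelian normal subgroup of $H_1$. Its preimage in $H$ contradicts Lemma \ref{lem:abelian}.

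Auslander's theorem \cite[Theorem 8.24]{Raghunathan} says that the closure of the image of a discrete subgroup, in the quotient by a closed connected solvable normal subgroup, has solvable identity component. For the image of $H_1$ in the semisimple group $Z_1/R$, this component is normal by Zariski density, so it is trivial. Thus $H\to Z_1/R$ has compact kernel and discrete image, and is proper. Finally, $Z_1/R$ has finite center, so the image of $N$ in it is relatively compact. The lemma follows.
\end{proof}

Write $\mf g/\mf r=\bigoplus\mf g_i$ as a sum of simple Lie algebras, and let $\pi_i:G\to GL(\mf g_i)$ be the adjoint action. Number the factors so that $\pi_i(Z)$ is non-amenable exactly for $1\le i\le k$. Possibly $k=0$. Put
$$\pi=(\pi_1,\dots,\pi_k):G\to\bar G=\prod_{i=1}^k\pi_i(G),\qquad Y=\St\cap\ker\pi .$$
The map $\pi$ is onto, and $\bar G$ has trivial center.

\begin{lemma}\label{lem:kernel}
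The map $\pi$ is proper on every closed controlled set. The group $Y$ is a normal algebraic subgroup of $G$, and equals $G\cap V$, where $V$ is the algebra of all matrices $x$ for which $\{h^{-1}xh:h\in H\}$ is bounded.
\end{lemma}

\begin{proof}
The group $Z\cap\ker\pi$ has amenable image under every $\pi_i$, including those with $i>k$. The common kernel of all the $\pi_i$ is amenable, so $Z\cap\ker\pi$ is amenable. Also $\pi(Z)$ is closed, being algebraic. By Lemma \ref{lem:proper}, $\pi$ is proper on $H$. It is then proper on $HC$ for each compact $C$, which gives the first statement.

The $H$-conjugacy class of an element of $Y$ is a controlled subset of $\ker\pi$, so it is relatively compact. Thus $Y\subset G\cap V$.

Conversely, $G\cap V$ is an algebraic group. The $H$-conjugacy class of $y\in G\cap V$ is bounded and has constant determinant, so it is relatively compact in $G$. The formula $yh=h(h^{-1}yh)$ now shows that $G\cap V\subset\St$. If $s\in\St$, then $s^{-1}H\subset HC$ with $C$ compact, and it follows that $sVs^{-1}\subset V$. By Zariski density, $G\cap V$ is normal in $G$. Its Lie algebra lies in $V$, so it projects to an ideal of $\bigoplus_{i\le k}\mf g_i$ on which $H$ is bounded. But $H$ is unbounded on each of these factors, since $\pi_i(Z)$ is not compact. So $\pi(G\cap V)$ is a finite normal subgroup of $\bar G$, and is trivial.
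\end{proof}

Bounded conjugacy classes play a similar part in the study of quasihomomorphisms to algebraic groups in \cite{DFHM}.

\begin{lemma}\label{lem:nopaths}
If $B$ is closed and controlled, then every path in $\pi(B)$ is constant.
\end{lemma}

\begin{proof}
The Lie algebra $\mf p$ is an ideal of $\mf g$, and $H$ is bounded on it by Lemma \ref{lem:limit}. As in the last proof, this forces $\pi(P)=1$.

The map $B\to\pi(B)$ is proper, hence a quotient map. Two points of $B$ in the same fiber differ by an element of $Y$. So $\pi(b)\mapsto bY$ is a continuous map $\pi(B)\to G/Y$. Since $G\to G/Y$ is a fiber bundle, any path in $\pi(B)$ lifts to a path in $BY\subset\St$. The lift stays in one coset of $P$, so the original path is constant.
\end{proof}

\subsection{Spectral radii}

To construct paths we need many independent rates of expansion. The next lemma is proved by the method of Prasad and Rapinchuk \cite{PrR}. Write $\lambda(\g)$ for the spectral radius of a matrix $\g$.

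\begin{lemma}\label{lem:spectral}
If $\G\subset GL_d(\R)$ is a group with non-amenable Zariski closure, then the numbers $\log\lambda(\g)$, $\g\in\G$, span an infinite dimensional vector space over $\Q$.
\end{lemma}

\begin{proof}
Replace $\R^d$ by the sum of its composition factors. This changes neither the eigenvalues nor the hypothesis, and makes the Zariski closure reductive. Pass to a subgroup of finite index and then to its commutator subgroup. The Zariski closure is now a Zariski connected semisimple group $\mathbf L$ with $\mathbf L(\R)$ noncompact. A Zariski dense subgroup of such a group contains a finitely generated one \cite[Theorem 3]{Tits}, so we may take $\G$ to be finitely generated.

Suppose that the span has finite dimension. Then there is a finitely generated field $\Bbbk\subset\R$ which contains the entries of $\G$ and a positive power of each $\lambda(\g)$. By Cassels' theorem \cite{Cassels}, for some prime $p$ there is an embedding $\Bbbk\to\Q_p$ under which $\G\subset GL_d(\Z_p)$. Extend it to the algebraic closures. The closure of $\G$ in $\mathbf L(\Q_p)$ is compact, and its Lie algebra is an ideal. The ideal cannot be proper, for then $\G$ would have finite image in a nontrivial connected quotient of $\mathbf L$. So this closure is open.

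The group $\mathbf L$ has a maximal torus which is anisotropic over $\Q_p$ \cite[Theorem 6.21]{PlR}. The conjugates of its regular $\Q_p$-points form an open subset of $\mathbf L(\Q_p)$ which meets every neighborhood of the identity. So there is a coset $\g_0\G_1\subset\G$ of a finite index subgroup $\G_1$, each element of which lies in an anisotropic $\Q_p$-torus.

Let $\g$ be in this coset. The number $\lambda(\g)^2$ is a product of two eigenvalues of $\g$, so it equals $\chi(\g)$ for a character $\chi$ of that torus. The product of the Galois conjugates of $\chi$ is defined over $\Q_p$, hence trivial. Some power $\chi(\g)^q$ with $q\ge1$ lies in $\Q_p$, so all these conjugates take the same value on $\g^q$. Therefore $\chi(\g)$ is a root of unity, and $\lambda(\g)=1$.

It follows that $|\tr(\delta\g)|\le d$ for all $\delta\in\g_0\G_1$ and $\g\in\G_1$. The real linear span of $\mathbf L(\R)$ is a semisimple algebra, so its trace form is nondegenerate, and it is spanned by $\g_0\G_1$. Hence $\G_1$ is bounded. Then $\mathbf L(\R)$ is compact, a contradiction.
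\end{proof}

\subsection{Discreteness}

The group $H$ need not act irreducibly on the $\mf g_i$, or even semisimply. We get around this by using $H$ to expand and a fixed finite list of elements of $\St$ to put things in general position.

\begin{proposition}\label{prop:discrete}
If $B$ is controlled, then $\pi(B)$ does not accumulate at the identity.
\end{proposition}

\begin{proof}
Suppose that $\exp v_l\in\pi(B)$, where $v_l=(v_{l,1},\dots,v_{l,k})\in\bigoplus_{i\le k}\mf g_i$ is nonzero and $v_l\to0$. We will contradict Lemma \ref{lem:nopaths}.

{\bf Step 1: limits of powers.} By Lemma \ref{lem:spectral} we can choose $a_1,\dots,a_r\in H$ with the following property. If $\lambda_{ij}$ is the spectral radius of $\pi_i(a_j)$, then for each $i\le k$ the numbers $\log\lambda_{i1},\dots,\log\lambda_{ir}$ span a space of dimension greater than $k$ over $\Q$. All $\lambda_{ij}\geq1$, as the determinants are $1$. Using operator norms, put
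$$\nu_i(N)=\prod_{j=1}^r\|\pi_i(a_j)^N\| .$$
Then $\nu_i(N)\to\infty$, and the ratios $\nu_i(N+1)/\nu_i(N)$ are bounded. For large $l$, let $N_l$ be the largest $N\ge0$ with $\max_i\nu_i(N)\|v_{l,i}\|\le1$. Then $N_l\to\infty$, and the value of this maximum at $N=N_l$ is bounded away from zero. After passing to a subsequence,
$$\nu_i(N_l)v_{l,i}\to w_i,\qquad \frac{\pi_i(a_j)^{N_l}}{\|\pi_i(a_j)^{N_l}\|}\to\tau_{ij}\neq0,$$
and the set $I=\{i:w_i\neq0\}$ is not empty.

Write $\pi_i(a_j)=e_{ij}hu$ with commuting elliptic, hyperbolic and unipotent factors. The eigenspaces of $h$ with eigenvalue less than $\lambda_{ij}$ contribute nothing to $\tau_{ij}$. On the top eigenspace, $\|(u-1)u^N\|/\|u^N\|\to0$. So $h\tau_{ij}=\lambda_{ij}\tau_{ij}$ and $u\tau_{ij}=\tau_{ij}$, whence
\begin{equation}\label{eq:tau}
\pi_i(a_j)^m\tau_{ij}=\lambda_{ij}^m\,e_{ij}^m\,\tau_{ij}\qquad(m\in\Z).
\end{equation}

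{\bf Step 2: a line of scalings.} Let $K_{ij}$ be the closure of the group generated by $e_{ij}$. It is a compact Abelian Lie group. Define a homomorphism
$$\theta:\Z^r\to\R^I\times\prod_{i\in I,\ j\le r}K_{ij},\qquad \theta(m)=\Big(\big(\textstyle\sum_jm_j\log\lambda_{ij}\big)_i,\ \big(e_{ij}^{m_j}\big)_{i,j}\Big),$$
and let $T$ be the closure of its image. The projection of $T$ to $\R^I$ is closed, since the other factor is compact. It contains a free Abelian group of rank greater than $k\ge|I|$, so it is not discrete. Hence $T$ has a one parameter subgroup $t\mapsto\big((c_it)_i,(\kappa_{ij}(t))_{i,j}\big)$ with $c_{i_0}\neq0$ for some $i_0\in I$.

{\bf Step 3: general position.} Being Zariski dense in $G$, the group $\St$ acts irreducibly on $\mf g_{i_0}$. So we can choose $g_r,g_{r-1},\dots,g_1\in\St$, in this order, such that
\begin{equation}\label{eq:nonzero}
\tau_{i_01}\,\pi_{i_0}(g_1)\,\tau_{i_02}\,\pi_{i_0}(g_2)\cdots\tau_{i_0r}\,\pi_{i_0}(g_r)\,w_{i_0}\neq0 .
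\end{equation}
The set $A=Hg_1Hg_2\cdots Hg_r$ is controlled. So is the closure $B'$ of $ABA^{-1}$.

{\bf Step 4: the path.} Define a continuous map $\Phi:T\to\bigoplus_{i\le k}\mf g_i$ as follows. Its components outside $I$ are zero, and for $i\in I$,
$$\Phi(x,\kappa)_i=e^{x_i}\,\kappa_{i1}\tau_{i1}\pi_i(g_1)\cdots\kappa_{ir}\tau_{ir}\pi_i(g_r)\,w_i .$$
Fix $m\in\Z^r$, and put $b_l=a_1^{m_1+N_l}g_1\cdots a_r^{m_r+N_l}g_r\in A$. By Step 1 and \eqref{eq:tau}, the vectors $\pi(b_l)v_l$ converge to $\Phi(\theta(m))$. Also
$$\exp(\pi(b_l)v_l)=\pi(b_l)\exp(v_l)\pi(b_l)^{-1}\in\pi(B').$$
The set $\pi(B')$ is closed by Lemma \ref{lem:kernel}, and it does not depend on $m$. So it contains $\exp\Phi(\theta(\Z^r))$, and therefore all of $\exp\Phi(T)$.

Restrict $\Phi$ to the one parameter subgroup of Step 2. Its $i_0$ component is $e^{c_{i_0}t}$ times a bounded function, and it is nonzero at $t=0$ by \eqref{eq:nonzero}. So its norm takes all sufficiently small positive values. Since $\exp$ is injective near zero, we obtain a nonconstant path in $\pi(B')$. This contradicts Lemma \ref{lem:nopaths}.
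\end{proof}

\section{Envelopes}\label{sec:envelopes}

We can now show that each Hausdorff class has a largest member, up to conjugacy and finite index.

\begin{theorem}\label{thm:precise}
Let $H$ be any subgroup of an algebraic group $G$. There is a closed subgroup $E\sim H$ of $G$, containing a finite index subgroup of $H$, with the following property. For every subgroup $H'\sim H$ of $G$ there is $g\in G$ such that
\begin{itemize}
\item[(a)] $E$ contains a finite index subgroup of $gH'g^{-1}$;
\item[(b)] $\{e^{-1}g^{\pm1}e:e\in E\}\prec E^0$.
\end{itemize}
\end{theorem}

Since $g^{\pm1}e=e(e^{-1}g^{\pm1}e)$, condition (b) implies $gE\sim E$. Hence $gH'g^{-1}\sim gH'\sim E$, and the subgroup in (a) is cobounded in $E$.

\begin{proof}
We use induction on $\dim G$. It is enough to prove the theorem for the closure of $H$, or for a finite index subgroup. So we may assume that $H$ is closed and lies in the identity component $Z$ of its Zariski closure. Every $H'\sim H$ lies in $\St$, and may be replaced by a finite index subgroup. We may therefore replace $G$ by the identity component of the Zariski closure of $\St$. Now $G$ is connected and $\St$ is Zariski dense in it.

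Suppose first that $H$ is not reduced. Let $q:G\to G/N$ be the quotient given by Proposition \ref{prop:normal}. By induction there is a group $E_1$ as in the theorem for $q(H)$. Put $E=q^{-1}(E_1)$. It contains a finite index subgroup of $H$, and $E\prec NH\prec H$ because $N$ is controlled. If $H'\sim H$ then $q(H')\sim q(H)$. Let $g$ be a lift of the element provided for $q(H')$. Then (a) holds. The set in (b) is $\prec q^{-1}(E_1^0)=E^0N$. Finally $E^0N\prec E^0$, because $N^0\subset E^0$ and $N/N^0$ is finite.

Now suppose that $H$ is reduced, so that section \ref{sec:reduced} applies. The group $H$ acts by conjugation on the algebra $V$ of Lemma \ref{lem:kernel}. The closure $Q$ of its image in $GL(V)$ is compact, and acts on $Y=G\cap V$ by automorphisms. The Lie group $Y\rtimes Q$ has finitely many components. In such a group every compact subgroup lies in a maximal one, and all maximal compact subgroups are conjugate \cite[Chapter XV]{Hochschild}. A maximal compact subgroup containing $Q$ has the form $K\rtimes Q$, where $K\subset Y$ is compact and normalized by $H$. Put $E=KH$. This is a closed group containing $H$ cocompactly.

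Let $H'\sim H$, say $H'\subset HC$ with $C$ compact. Then $H'\subset HC'$, where $C'=C\cap HH'$ is relatively compact and controlled. If $\pi(C')$ were infinite, then $\pi(C'^{-1}C')$ would accumulate at the identity. So $\pi(C')$ is finite by Proposition \ref{prop:discrete}. Thus $\pi(H')$ is covered by finitely many cosets of $\pi(H)$, and $H''=H'\cap\pi^{-1}(\pi(H))$ has finite index in $H'$. Since $H''\subset\St$, we have $H''\subset YH$.

Let $\Delta$ be the preimage of $H''$ under the multiplication homomorphism $Y\rtimes H\to YH$. The $Y$-coordinates of the elements of $\Delta$ lie in $H''H\cap\ker\pi$, which is relatively compact by Lemma \ref{lem:kernel}. So $\Delta$ has relatively compact image in $Y\rtimes Q$. This image can be conjugated into $K\rtimes Q$. As $Y\rtimes Q=QY$, we can do so by an element $g\in Y$. Then $g\Delta g^{-1}\subset K\rtimes H$, and hence $gH''g^{-1}\subset E$. This is (a). The $H$-conjugacy classes of $g^{\pm1}$ are relatively compact and $E=HK$, which gives (b).
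\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hausdorff}]
Clearly (3) implies (2), and (2) implies (1). Assume (1), and conjugate so that $H_1\sim H_2$. Let $E_i$ be an envelope of $H_i$, and let $E$ be given by Theorem \ref{thm:precise} for $H_1$. Since $E_i\sim H_1$, there is $g_i$ such that $L_i=E\cap g_iE_ig_i^{-1}$ has finite index in $g_iE_ig_i^{-1}$ and is cocompact in $E$. As $E_i$ is saturated, $\dim L_i=\dim E$. So $L_i$ is open and cocompact in $E$, hence of finite index. Then $L_1\cap L_2$ has finite index in both $g_1E_1g_1^{-1}$ and $g_2E_2g_2^{-1}$.
\end{proof}

\subsection{Discrete subgroups}

If a discrete group is cocompact in a Lie group $E$, then it meets the open subgroup $E^0$ cocompactly. We use this several times below.

\begin{proof}[Proof of Corollary \ref{cor:conjecture}]
Let $E$ be given by Theorem \ref{thm:precise} for $\G$. The group $E^0$ is normalized by the Zariski dense group $\G\cap E$, so it is normal in $G$. It meets $\G$ cocompactly, so it is trivial. Thus $E$ is discrete, and commensurable with $\G$.

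Let $H'\sim\G$, and take $g$ as in the theorem. By (b), $E$ acts boundedly by conjugation on the linear span of the $E$-conjugates of $g$. By Zariski density, $G$ preserves this span and acts on it through a compact group. As $G$ has no compact factors, the action is trivial. So $g$ is central, and a finite index subgroup of $H'$ is cobounded in $E$. Since $E$ is discrete, that subgroup has finite index in $E$.
\end{proof}

Without Zariski density, the obvious obstruction to rigidity is still the only one.

\begin{corollary}\label{cor:discrete}
For a discrete subgroup $\G$ of an algebraic group $G$, the following are equivalent.
\begin{enumerate}
\item Every subgroup Hausdorff equivalent to $\G$ is commensurable with a conjugate of $\G$.
\item There is no nontrivial closed connected subgroup $M$ which is normalized by a finite index subgroup $\G_0$ of $\G$ and meets $\G$ cocompactly.
\end{enumerate}
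\end{corollary}

\begin{proof}
If $M$ exists, then $\G_0M$ is an uncountable group at finite distance from $\G$. If not, then $\G$ is saturated. By Theorem \ref{thm:hausdorff}, an envelope of an equivalent group $H$ is then commensurable with a conjugate of $\G$. This envelope is discrete, so it is also commensurable with $H$.
\end{proof}

{\bf Example: Zariski dense holonomy.} Let $n\ge2$, and suppose that the Zariski closure of $H\subset\glnr$ contains $\slnr$. The Lie algebra of an envelope of $H$ is an $\slnr$-submodule of $\mf{gl}_n=\mf{sl}_n\oplus\R$, and there are only four of these. So, up to commensurability, the envelope is one of:
\begin{itemize}
\item $\glnr$;
\item $\slnr$;
\item $\R_{>0}\times\G$, with $\G$ discrete, Zariski dense and not cocompact in $\slnr$;
\item $H$ itself, when $H$ is discrete and meets none of $\R_{>0}$, $\slnr$ and $\glnr$ cocompactly.
\end{itemize}
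By Theorem \ref{thm:hausdorff}, the only Hausdorff equivalences among the groups in this list come from conjugacy and commensurability. This extends the Zariski dense part of the list in \cite[section 4.2]{Whyte} from $n=2$ to all $n$.

\section{Applications}\label{sec:applications}

\subsection{Graphs of $\Z^n$s}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The type is a quasi-isometry invariant by Whyte's Theorem. For type II the statement is \cite[Theorem 1.1]{FM}. For type III it follows from Whyte's Theorem and Theorem \ref{thm:hausdorff}.

For type I, let $\rho_1$ and $\rho_2$ be representations of a group $F$, and let $D$ be as in the statement. It acts on matrices by $(d_1,d_2)\cdot x=d_1xd_2^{-1}$. We claim that $g\in\glnr$ intertwines the two projections of $D^+$ if and only if
\begin{equation}\label{eq:bounded}
\{\rho_1(\g)^{-1}g\rho_2(\g):\g\in F\}\text{ is relatively compact in }\glnr .
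\end{equation}
If $D^+$ fixes $g$, then the orbit $D\cdot g$ is compact, which gives \eqref{eq:bounded}. Conversely, \eqref{eq:bounded} implies that $F$ acts boundedly on the span of its orbit. Then $D$ acts on this span through a compact group, so its split one parameter subgroups act trivially.

Suppose that \eqref{eq:bounded} holds. Consider the bijection $(v,\g)\mapsto(gv,\g)$ from $\R^n\rtimes_{\rho_2}F$ to $\R^n\rtimes_{\rho_1}F$. If $(v,\g)^{-1}(v',\g')=(w,\delta)$, then the corresponding quotient of the images is $(\rho_1(\g)^{-1}g\rho_2(\g)w,\delta)$. So the map and its inverse are coarse Lipschitz for the word metrics given by compact generating sets. The cocompact lattices $\Z^n\rtimes_{\rho_i}F$ are therefore quasi-isometric.

Conversely, let $G_1$ and $G_2$ be quasi-isometric, with finite index subgroups $\Z^n\rtimes F_i$, where $F_i\subset\glnz$ is free. The $F_i$ are finitely generated and non-Abelian, and up to conjugacy they have finite index in the holonomies. Apply Whyte's Theorem and Theorem \ref{thm:hausdorff}. After passing to finite index subgroups, there is $g$ such that $F_1$ and $gF_2g^{-1}$ are cocompact in one closed group $E$.

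The group $F_1\cap E^0$ is a cocompact lattice in $E^0$. So it is a finitely generated normal subgroup of $F_1$, and is either trivial or of finite index. A connected Lie group has at most two ends, so it is trivial, and $E^0$ is compact. The torsion free discrete groups $F_1$ and $gF_2g^{-1}$ therefore embed in $E/E^0$ with finite index. Let $F$ be the intersection of their images. The inverse maps give faithful representations $\rho_i:F\to F_i$ with finite index images, and $g\rho_2(\g)g^{-1}\in\rho_1(\g)E^0$ for all $\g\in F$. This gives \eqref{eq:bounded}.
\end{proof}

\subsection{Rigidity of semi-direct products}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By \cite[Theorem 2]{MSW} and the quasi-isometric rigidity of $\Z^n$, a finitely generated group quasi-isometric to a graph of $\Z^n$s is again one. So the proof just given applies, with $F_1=F$. We obtain $\rho_1,\rho_2:F'\to\glnz$ and $g$ satisfying \eqref{eq:bounded}, with $\rho_1(F')$ of finite index in $F$. Passing to a finite index subgroup, we may assume that $D=\mathbf D(\R)$ for a Zariski connected $\Q$-group $\mathbf D$.

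Let $\mathbf K$ be the Zariski identity component of the kernel of the first projection of $\mathbf D$. The orbit $D\cdot g$ is compact, so $\mathbf K(\R)$ is compact. Thus $\mathbf K$ is a reductive normal $\Q$-subgroup. Divide $\mathbf D$ by its unipotent radical, and then by a normal $\Q$-subgroup which is an almost direct complement to the image of $\mathbf K$. This gives a surjective $\Q$-morphism onto a Zariski connected group $\mathbf K'$ isogenous to $\mathbf K$. The image of $\mathbf D(\Z)$ lies in an arithmetic subgroup of the compact group $\mathbf K'(\R)$, so it is finite. It is also Zariski dense. Hence $\mathbf K$ is trivial.

So the first projection is an isogeny onto the Zariski identity component of $Z$. Since $Z^+$ has finite index in $Z$, the group $D^+$ has finite index in $D$. Consequently $\rho_1(\g)g=g\rho_2(\g)$ for all $\g$ in a finite index subgroup $F''$ of $F'$. These are rational linear equations for $g$, so they have a nonsingular integer solution $g'$. The map $(v,\g)\mapsto(g'v,\g)$ embeds $\Z^n\rtimes_{\rho_2}F''$ in $\Z^n\rtimes_{\rho_1}F''$ with finite index.
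\end{proof}

{\bf Example: compact factors.} Let $\mathcal O=\Z[\sqrt2]$, and write a bar for Galois conjugation. The form $f=x^2+y^2-\sqrt2z^2$ is indefinite and $\bar f$ is definite. Let $F\subset SO(f,\mathcal O)$ be free of rank two. Let $\rho_1$ be its action on $(\mathcal O^3)^3\cong\Z^{18}$. The $3\times3$ matrices $X$ over $\mathcal O$ with $\bar X^{T}=X$ form a free Abelian group of rank $9$, on which $F$ acts by $X\mapsto\g X\bar\g^{T}$. Let $\rho_2$ be the sum of this action and the trivial action on $\Z^9$.

Both representations are faithful, and both extend to $SO(2,1)\times SO(3)$. If $W$ and $W'$ are the standard representations of the two factors, the extensions are $(W\oplus W')^3$ and $(W\otimes W')\oplus\R^9$. On $SO(2,1)$ both restrict to $W^3\oplus\R^9$. An isomorphism $g$ between these restrictions satisfies \eqref{eq:bounded}, because $SO(3)$ is compact. So the groups $\Z^{18}\rtimes_{\rho_i}F$ are quasi-isometric.

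They are not abstractly commensurable. Every finite index subgroup of the second has infinite center. Every finite index subgroup of the first has trivial center, since finite index subgroups of $F$ are centerless and fix no nonzero vector of $W$. So the hypothesis on $Z$ in Theorem \ref{thm:rigid} cannot be dropped.

\subsection{Undecidability}

\begin{corollary}
No algorithm decides, given two finite graphs of groups with all vertex and edge groups $\Z^4$, whether their fundamental groups are quasi-isometric.
\end{corollary}

\begin{proof}
We first check that $\Lambda=SL_2(\Z)\times SL_2(\Z)\subset GL_4(\R)$ satisfies condition (2) of Corollary \ref{cor:discrete}. A group $M$ as in that condition is normalized by $L=SL_2(\R)\times SL_2(\R)$, by Zariski density. If $M$ is noncompact, then $M\cap L$ is an infinite normal subgroup of $L$, so it contains a factor. This is impossible, since $M\prec\Lambda$ and $SL_2(\Z)$ is not cocompact. If $M$ is compact, then $L$ centralizes it. The centralizer of $L$ is $(\R^*)^2$, so $M$ is trivial.

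We now use Mihailova's fiber product \cite{Mihailova}. Let $Q=\langle x_1,\dots,x_m\mid r_1,\dots,r_s\rangle$ be a finite presentation with $m\ge2$. Realize the free group on the $x_i$ as an explicit finite index subgroup $F_m$ of $SL_2(\Z)$. The elements $(x_i,x_i)$ and $(1,r_j)$ generate the group $H_Q$ of pairs with the same image in $Q$. It has index $|Q|$ in $F_m\times F_m$. Let $G_Q=\Z^4\rtimes F_{m+s+1}$, where the free generators act by these $m+s$ matrices and by the identity. This is a graph of $\Z^4$s with holonomy $H_Q$. The kernel of its holonomy map contains a non-Abelian free group, so it has type III.

Let $G_0$ be the group obtained from one fixed presentation of the trivial group. By Whyte's Theorem, $G_Q$ is quasi-isometric to $G_0$ if and only if $H_Q$ is Hausdorff equivalent to $\Lambda$. This holds if $Q$ is finite. Conversely, if it holds, then $H_Q$ is commensurable with some $g\Lambda g^{-1}$ by Corollary \ref{cor:discrete}. Taking Zariski closures gives $gLg^{-1}=L$. So $H_Q$ is a lattice in $L$, it has finite index in $\Lambda$, and $Q$ is finite. By the Adian--Rabin theorem \cite{Rabin}, finiteness of $Q$ is undecidable.
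\end{proof}

\end{document}
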